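\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{question}{Question}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}

\title[Finitely many conjugacy classes]{An infinite finitely presented simple group with finitely many conjugacy classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We construct an infinite finitely presented simple group with at most seven conjugacy classes. It is torsion-free and divisible, has Kazhdan's property~(T), and has exponential word growth but bounded conjugacy growth. Every countable torsion-free group with solvable power problem embeds into such a group. Our method also yields an infinite finitely presented group that is a quotient of every non-elementary hyperbolic group.
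\end{abstract}
\maketitle

\section{Introduction}

There are two basic ways to measure a ball in a finitely generated group. Counting its elements gives the word growth, and counting the conjugacy classes that meet it gives the \emph{conjugacy growth}. For the fundamental group of a closed Riemannian manifold, the first reflects volumes in the universal cover and the second the number of free homotopy classes of short closed geodesics.

In familiar classes of groups, exponential word growth has two strong consequences: the growth rate is bounded away from~$1$ uniformly over generating sets, and the conjugacy growth is exponential as well. For the latter see~\cite{BCLM,GS,HO}. Both implications fail for finitely generated groups in general, but the classical counterexamples are infinitely presented. Sauer and Schesler~\cite{SS} recently showed that the first implication fails for finitely presented groups, by proving that Thompson's simple group $V$ has non-uniform exponential growth. The present paper concerns the second implication, and its most extreme failure.

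Higman, Neumann and Neumann~\cite{HNN} constructed countably infinite groups with two conjugacy classes. Ivanov found infinite finitely generated groups with finitely many conjugacy classes, see~\cite[\S41]{OlBook}, and Osin~\cite{Osin} found such groups with exactly two. These groups are limits of infinite sequences of small cancellation quotients. The same is true of Guba's finitely generated divisible groups~\cite{Guba} and of the verbally complete groups of Mikhajlovskii and Ol'shanskii~\cite{MikOl}. None of them is finitely presented, which leaves two well-known questions.

\begin{question}
Is there an infinite finitely presented group with finitely many conjugacy classes?
\end{question}

\begin{question}
Is there a non-trivial finitely presented divisible group?
\end{question}

We answer both affirmatively. A countable group, given with an enumerated set of generators, has \emph{solvable power problem} if an algorithm decides for given $g,h$ whether $h\in\langle g\rangle$. A group is \emph{verbally complete} if every non-trivial element of a free group induces a surjective word map on it. Verbally complete groups are divisible.

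\begin{introtheorem}\label{thm:main}
Every countable torsion-free group $K$ with solvable power problem embeds into an infinite finitely presented torsion-free simple group $G$ such that
\begin{enumerate}
\item $G$ has at most seven conjugacy classes;
\item $G$ is verbally complete;
\item $G$ is a quotient of every non-elementary torsion-free hyperbolic group.
\end{enumerate}
\end{introtheorem}

By (3), the group $G$ has property~(T). In particular it has exponential word growth, while its conjugacy growth is bounded. Since $G$ is finitely presented, there is a closed $4$-manifold with infinite fundamental group and only finitely many free homotopy classes of loops.

Common quotients play an important role in the study of growth. Ol'shanskii~\cite{Ol93} constructed infinite common quotients of hyperbolic groups, Minasyan and Osin~\cite{MO} constructed acylindrically hyperbolic ones, and the latter are a key tool in~\cite{SS}. These constructions again impose infinitely many relations. We show that finitely many suffice.

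\begin{introtheorem}\label{thm:quotient}
There is an infinite finitely presented group that is a quotient of every non-elementary hyperbolic group.
\end{introtheorem}

Higman's theorem~\cite{Higman} derives a recursive set of relations from a finite one, at the price of new generators. For properties that concern \emph{all} elements, the relations have to apply to the new generators too. This difficulty is visible in the finitely presented torsion-by-cyclic groups of Ol'shanskii and Sapir~\cite{OS03}. For periodicity it was recently overcome by means of Steinberg groups over finitely presented algebras~\cite{OAI}. Our approach is different and has three ingredients.

First, any relation in the colimit of a triangle of groups can be split into relations between generic elements, each of which takes place in a single vertex group. This does not disturb the geometry, and the pieces can be supplied by a Higman embedding inside the vertex groups. Second, the relevant form of hyperbolicity is certified by first-order sentences, whose proofs a program can search for. Third, by Kleene's recursion theorem, the program that supplies the relations may refer to the group it defines. It takes a step only after proving that the group would be non-degenerate \emph{if this step were its last}, and it stops if it ever observes a collapse. Hence no collapse occurs. Self-reference is used in a related spirit in the fixed-point tile sets of Durand, Romashchenko and Shen~\cite{DRS}. The individual steps that make elements conjugate follow Osin~\cite{Osin}.

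Our argument needs to keep the classes in the three edge groups apart from the remaining classes in the three vertex groups. We therefore do not settle the following.

\begin{question}
Is there an infinite finitely presented group with exactly two conjugacy classes?
\end{question}

\section{Background on effective constructions}\label{sec:effective}

We call a countable group \emph{tame} if it is torsion-free and has solvable power problem. Tame groups have solvable word problem. A subgroup is \emph{decidable} if its membership problem is solvable. We write ${}^*A$ for the ultrapower of a structure $A$ with respect to a fixed non-principal ultrafilter on $\mathbb N$.

\begin{lemma}\label{lem:tame}
Tameness is preserved by finite direct products, by free products of uniformly given sequences, and by amalgams and HNN extensions along decidable subgroups with computable identifications. The factors are decidable. In free products, amalgams and HNN extensions one can decide whether an element is conjugate into a factor, and find a conjugator. All algorithms are uniform in the data.
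\end{lemma}
\begin{proof}
Reduced and cyclically reduced forms can be computed, and elements of finite order are conjugate into factors. To decide whether $h\in\langle g\rangle$, conjugate both so that $g$ is cyclically reduced. Either $g$ lies in a factor, or the length of $h$ bounds the exponent. In a direct product, a non-trivial coordinate of $g$ determines the exponent.
\end{proof}

We need the following version of Higman's theorem; compare~\cite{OS05}.

\begin{lemma}\label{lem:higman}
Every finitely generated tame group $N$ is a decidable subgroup of a finitely presented tame group.
\end{lemma}
\begin{proof}
By~\cite[Theorem~1.1]{BORS}, a finitely generated group with solvable word problem is an undistorted, hence decidable, subgroup of a finitely presented group with solvable word problem. Let $H\geq N$ be such a group. Choose an epimorphism $\pi\colon F\to H$ from a finitely generated free group with a free factor $F_0$ that maps onto~$N$. The Mihailova subgroup $L=\{(u,v)\in F\times F\mid \pi(u)=\pi(v)\}$ is finitely generated and decidable. Thus
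\[
D=\langle F\times F,\,t\mid [t,L]=1\rangle
\]
is finitely presented and tame. Identify $F_0$ with $F_0\times1$. Then $R=F_0\cap L$ is the kernel of $F_0\to N$, and $J=\langle F_0,t^{-1}F_0t\rangle\cong F_0*_RF_0$.

The set $F_0L=\{(u,v)\mid \pi(uv^{-1})\in N\}$ is decidable. A reduced word $k_0t^{\pm1}k_1\cdots$ lies in $\langle F_0,t\rangle$ if and only if $k_0=fl$ with $f\in F_0$, $l\in L$, and the shorter word $lk_1\cdots$ lies in $\langle F_0,t\rangle$. The choice of $f$ is immaterial. So $\langle F_0,t\rangle$ is decidable. So is $J$, which consists of its elements whose reduced sequence of $t$-exponents is $(-1,1,\dots,-1,1)$.

Let $\phi\colon J\to N$ be $\pi$ on $F_0$ and trivial on $t^{-1}F_0t$. The group
\[
\langle D\times N,\,s\mid s^{-1}(j,1)s=(j,\phi(j)),\ j\in J\rangle
\]
is finitely presented by Higman's rope trick~\cite[Section~IV.7]{LS}. By Lemma~\ref{lem:tame} it is tame and contains $N$ as a decidable subgroup.
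\end{proof}

Throughout, $E_0=F(a,b)$ is a free group, $t_n=b^{-n}ab^n$, and $T\leq E_0$ is the decidable subgroup with basis $t_1,t_2,\dots$.

\begin{lemma}\label{lem:E}
There is a tame group $E$, containing $E_0$ as a decidable subgroup, in which all non-trivial elements are conjugate and which has the following property. For every finite set $\Phi$ of non-trivial elements of $E*F(z_1,\dots,z_k)$ there are distinct, arbitrarily large $n_1,\dots,n_k$ such that the substitution $z_i\mapsto t_{n_i}$ kills no element of $\Phi$.
\end{lemma}
\begin{proof}
Let $E$ be the union of a tower $E_{j+1}=\langle E_j,s_j\mid s_j^{-1}v_js_j=a\rangle$, where the computable sequence $v_j\in E_j$ runs through all non-trivial elements of the union. It suffices to show that $z_i\mapsto(t_{in})_n$ defines an embedding $E_j*F(z_1,\dots,z_k)\to{}^*E_j$ for every $j$.

For $j=0$ the image lies in $\langle a\rangle*{}^*\langle b\rangle$. The claim holds since the conjugates of $a$ by the elements of ${}^*\langle b\rangle$ are free, and the elements $(b^{in})_n$, $0\leq i\leq k$, lie in distinct cosets of $\langle b\rangle$. Suppose it holds for $j$, and let $1\neq v\in E_j$. An element of $E_j*F(z_1,\dots,z_k)$ whose image lies in ${}^*\langle v\rangle$ commutes with $v$. It therefore lies in $E_j$, and hence in $\langle v\rangle$. Taking $v=v_j$ and $v=a$, we see that words reduced with respect to $s_j$ remain reduced. Britton's lemma gives the claim for $j+1$.
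\end{proof}

\section{Presentations over triangles of groups}\label{sec:triangles}

A \emph{triangle} $\VV$ consists of groups $V_1,V_2,V_3$ and $E_{12},E_{13},E_{23}$, with embeddings of $E_{ij}=E_{ji}$ into $V_i$ and $V_j$. A \emph{presentation over $\VV$} is a pair $(U,R)$, where $U$ is a finite set of letters and $R$ is a finite set of words over
\[
X=V_1\sqcup V_2\sqcup V_3\sqcup U.
\]
Its group $G$ is generated by $X$, subject to the multiplication tables of the $V_i$, the identification of the two copies of each element of each $E_{ij}$, and the relators in~$R$. These relators have bounded length. Lengths and areas refer to this presentation. An \emph{extension} of $(U,R)$ is obtained by adding finitely many letters and relators.

\begin{definition}
The presentation is \emph{admissible} if
\begin{enumerate}[label=(A\arabic*)]
\item the $V_i$ embed into $G$, and $V_i\cap V_j=E_{ij}$ in $G$ for $i\ne j$;
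\item there is $C$ such that every word $w$ representing $1$ has area at most $C|w|$.
\end{enumerate}
It is \emph{strictly admissible} if moreover
\begin{enumerate}[label=(A\arabic*),start=3]
\item every element whose powers have bounded length is conjugate into some $V_i$.
\end{enumerate}
\end{definition}

Assuming (A1), we define a $2$-complex $Y$ with a $G$-action. Its vertices of \emph{colour}~$i$ are the cosets $gV_i$. It has edges $gE_{ij}$ from $gV_i$ to $gV_j$, and a free orbit of triangles $g\Delta$ with edges $gE_{12},gE_{13},gE_{23}$. For each $u\in U$ it has a free orbit of edges from $gV_1$ to $guV_1$. Each letter $x\in X$ determines a path from $V_1$ to $xV_1$: the edge just described if $x\in U$, the constant path if $x\in V_1$, and the path through the vertex $V_i$ along edges of $\Delta$ and $x\Delta$ if $x\in V_i$, $i\neq1$. Finally, $Y$ has a free orbit of cells for each relator in $R$.

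\begin{lemma}\label{lem:Y}
Assume \textup{(A1)}. The orbit map from $G$ to the $1$-skeleton of $Y$ is a quasi-isometry, and \textup{(A2)} holds if and only if $Y$ satisfies a linear isoperimetric inequality.
\end{lemma}
\begin{proof}
Paths in $Y$ and words can be converted into each other with linear change of length and at linear cost in area, and every defining relator gives a loop of bounded area in $Y$. Conversely, consider a diagram in $Y$ for the loop of a word $w$. Each side of an edge of colours $i\ne j$ comes with a triangle $g\Delta$, determined by the adjacent cell or by $w$. The elements $g$ on the two sides differ by an element of $E_{ij}$, and those around a vertex of colour $i$ lie in one coset of $V_i$. Insert an identification relator at each such edge, and at each vertex a polygon triangulated by the multiplication table of $V_i$. This gives a diagram for $w$ whose area is linear in $|w|$ and the original area.
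\end{proof}

\subsection*{Tree-like unions}
A \emph{coloured complex} is a connected $2$-complex with vertices coloured $1,2,3$, in which vertices of different colours are joined by at most one edge. For $Y$ this last condition is equivalent to $V_i\cap V_j=E_{ij}$. A \emph{tree-like union} of coloured complexes, called \emph{pieces} and indexed by the vertices of a tree, arises as follows. For each edge of the tree we glue the two pieces along a vertex, an edge or a triangle whose vertices have distinct colours, preserving the colours. These simplices are the \emph{separators}. The pieces containing a given cell form a subtree, and a path between two pieces meets all separators between them.

\begin{lemma}\label{lem:gluing}
Let $Z$ be a tree-like union of coloured complexes.
\begin{enumerate}
\item $Z$ is a coloured complex, and the pieces are isometrically embedded.
\item If the pieces satisfy a common linear isoperimetric inequality, then $Z$ satisfies a linear isoperimetric inequality.
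\item Let $g$ act compatibly on $Z$ and on the tree, preserving colours and without inversion. If $g$ has bounded orbits in $Z$, then it fixes a vertex of the tree or of $Z$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) If two pieces share two vertices, then all separators between them contain these vertices and the edge joining them. An excursion from a piece starts and ends in one separator, so it can be replaced by a path of length at most one.

(2) Assign each edge of a loop to a piece containing it, and consider the finite subtree spanned by these pieces. A maximal subpath assigned to a leaf has its endpoints in the adjacent separator. Replace it by the path of length at most one in that separator, and assign the latter to the neighbouring piece. If the subpath has length $l$, then either it is unchanged, or the loop becomes shorter by at least $l/2$ at a cost of at most $2Cl$. Removing the leaves one at a time, we fill a loop of length $n$ with at most $4Cn$ cells.

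(3) Suppose that $g$ has an axis in the tree, and let $\sigma$ be a separator on it. If $\sigma\cap g\sigma=\emptyset$, then the $g^n\sigma$ are pairwise disjoint, and $d(\sigma,g^n\sigma)\geq n$. So there is a vertex $y\in\sigma\cap g\sigma$. The vertices $y$ and $gy$ of $g\sigma$ have the same colour and are therefore equal.
\end{proof}

An \emph{edge enlargement} of $\VV$ replaces $E_{ij}$ by an overgroup $E'$, and $V_i,V_j$ by their amalgams with $E'$ over $E_{ij}$. A \emph{vertex enlargement} replaces $V_i$ by an overgroup $V'$.

\begin{corollary}\label{cor:enlarge}
Enlargements preserve admissibility and strict admissibility. The new group is $G*_{E_{ij}}E'$ or $G*_{V_i}V'$. The new complex is a tree-like union, over the Bass--Serre tree, of copies of $Y$ and of single edges or vertices.
\end{corollary}
\begin{proof}
The description of the group is clear, and the new vertex groups embed by the normal form theorem. They and the new edge groups are the stabilizers in the tree-like union, which is therefore the new complex. Apply Lemmas~\ref{lem:Y} and~\ref{lem:gluing}.
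\end{proof}

\subsection*{Certificates}
The next lemma is a form of Gromov's local-to-global principle~\cite{Gromov,Pap}. We include a proof since our presentations are infinite.

\begin{lemma}\label{lem:local}
There is a computable function $B(C,\ell)$ with the following property. If all relators of a presentation have length at most $\ell$, and every word $w$ of area at most $B(C,\ell)$ has area at most $C|w|$, then every word $w$ representing $1$ has area at most $2C|w|$.
\end{lemma}
\begin{proof}
By the planar separator theorem~\cite{LT}, one can compute $k$ such that every planar graph with $A$ vertices and degrees at most $\ell$ splits into components with at most $k$ vertices after deleting at most $A/(4C)$ edges. Put $B=2C\ell(k+1)+1$.

Let $w$ be a counterexample of least area $A$, and let $D$ be a minimal diagram for it. Removing one boundary cell shows that a simply connected subdiagram of perimeter $p$ has area at most $2C(p+\ell)+1$. Split the dual graph of $D$ as above. For a component $\kappa$, let $p_\kappa\leq\ell k$ be the number of sides of its cells that lie on $\partial D$ or are dual to deleted edges. Filling the holes of $\kappa$ gives a minimal diagram of perimeter at most $p_\kappa$, and hence of area at most $B$. So $|\kappa|\leq Cp_\kappa$. Summing over $\kappa$ gives $A\leq C|w|+A/2$, a contradiction.
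\end{proof}

We regard triangles as first-order structures with six sorts. If the letters from the vertex groups that occur in $R$ are given by constant symbols, then $(U,R)$ is a presentation over every triangle in which these symbols are interpreted.

\begin{proposition}\label{prop:certificate}
From $(U,R)$ one can compute a sequence of first-order sentences, called \emph{certificates}, such that the following hold.
\begin{enumerate}
\item If a triangle satisfies a certificate, then $(U,R)$ is strictly admissible over it.
\item Let $\Sigma$ be a theory of triangles, possibly in a larger language. If $(U,R)$ is strictly admissible over every model of $\Sigma$, then $\Sigma$ proves a certificate.
\end{enumerate}
The same holds with ``admissible'' in place of ``strictly admissible''.
\end{proposition}
\begin{proof}
There are finitely many shapes of diagrams of given perimeter and area. Hence the hypothesis of Lemma~\ref{lem:local}, which only needs checking for $|w|\leq B$, is a first-order sentence $\sigma_C$. Under $\sigma_C$, equality in $G$ of words of given lengths is first-order expressible, and so is (A1).

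Under $\sigma_C$ the Cayley graph is $\delta$-hyperbolic, with $\delta$ computable from $C$ and $\ell$ by the proof of~\cite[Theorem~III.H.2.9]{BH}. By~\cite[Theorem~1.4]{BF}, a finite set of isometries of a $\delta$-hyperbolic space that generates a group without loxodromic elements moves some point by at most an absolute multiple of $\delta$. So we can compute $r$ such that
\begin{equation}\label{eq:small}
\parbox{0.85\textwidth}{for each $n$, every non-loxodromic element has a conjugate $h$ with $|h^j|\leq r$ for $1\leq j\leq n$.}
\end{equation}
Let $\theta_{C,n}$ say that every $h$ with $|h^j|\leq r$ for $1\leq j\leq n$ is conjugate into a vertex group by a word of length at most $n$. The certificates are the conjunctions of $\sigma_C$, (A1) and $\theta_{C,n}$. They satisfy (1).

In (2), every model satisfies some $\sigma_C$. By compactness, $\Sigma$ proves $\sigma_1\vee\dots\vee\sigma_m$ for some $m$. By Lemma~\ref{lem:local} and the completeness theorem, it proves $\sigma_C$ for $C=2m$, and also (A1). If it proved no $\theta_{C,n}$, compactness would give a model and an element $h$ with $|h^j|\leq r$ for all $j$ that is not conjugate into a vertex group. This contradicts~(A3). For the last assertion, omit $\theta_{C,n}$.
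\end{proof}

\subsection*{Two extensions}
Recall that a loxodromic element $g$ is \emph{WPD} if for every $\varepsilon$ and every point $y$ there is $n$ such that only finitely many group elements move both $y$ and $g^ny$ by at most $\varepsilon$.

\begin{lemma}\label{lem:extend}
Let $(U,R)$ be admissible with group $G$, and suppose $V_1\ne1$.
\begin{enumerate}
\item If $G$ is torsion-free and $g\in G$ is loxodromic and WPD on $Y$, then there is an admissible extension with torsion-free group in which $g$ is conjugate into $V_1$.
\item If $H$ is a non-elementary hyperbolic group and $S\subseteq G$ is finite, then there is an admissible extension in whose group $S$ lies in a homomorphic image of $H$. This group is torsion-free if $G$ and $H$ are.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The maximal virtually cyclic subgroup containing $g$ is torsion-free, so it is of the form $\langle g_0\rangle$. It is hyperbolically embedded in $G$ with respect to a generating set whose word metric is equivalent to that of $X$; see \cite[Corollary~3.11]{AMS}. By~\cite[Theorem~4.24]{DGO}, there is a corresponding presentation relative to $\langle g_0\rangle$ with linear relative isoperimetric inequality, whose relators have bounded length and involve only finitely many powers of $g_0$. By (A2), these relators have bounded area in $Y$.

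Let $Y^c$ be obtained from $Y$ by adding cone vertices $h\langle g_0\rangle$ of colour $1$, a free orbit of edges from $hV_1$ to $h\langle g_0\rangle$, and a free orbit of cells coning off the path of $g_0$. By the preceding paragraph, $Y^c$ satisfies a linear isoperimetric inequality. Now add a letter $u$ and the relator $u^{-1}g_0uc^{-1}$, where $1\ne c\in V_1$. The new group is an HNN extension of $G$, so it is torsion-free and (A1) persists. Its complex is a tree-like union of copies of $Y^c$, with cone vertices glued to vertices $hV_1$. Lemma~\ref{lem:gluing} gives (A2).

(2) After dividing by the maximal finite normal subgroup, we may assume that $H$ has no non-trivial finite normal subgroup. Then $G*H$ is hyperbolic relative to $G$, and $H$ is a suitable subgroup in the sense of~\cite{Osin}. By~\cite[Theorem~2.4]{Osin}, there is a quotient of $G*H$ that contains $G$, is hyperbolic relative to $G$, has no new torsion, and in which $S$ lies in the image of $H$. Add a finite presentation of it relative to $G$. A word $w$ representing $1$ has a relative diagram with $O(|w|)$ new cells, in which every interior edge lies on a new cell~\cite[Lemma~2.15]{OsinMem}. The cells given by relations of $G$ thus have total perimeter $O(|w|)$ over $X$. Filling them by (A2) proves (A2) for the extension.
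\end{proof}

\section{Moving relations into the vertex groups}\label{sec:patterns}

We use two kinds of \emph{patterns}. Each is a finite triangulated disc, properly coloured by $1,2,3$, some of whose edges carry a transverse orientation and a letter of their own. The \emph{type} of a letter is the pair of colours of its edge, and $Z_{ij}$ is the set of letters of type $\{i,j\}$. A path that crosses edges reads a word in these letters.

\medskip
\noindent\textbf{Type 1: The naming pattern.}
This is the strip with vertices $v_0,\dots,v_8$, coloured by their index modulo $3$, and triangles $\sigma_j=v_jv_{j+1}v_{j+2}$ for $0\leq j\leq6$. Crossing from $\sigma_{j-1}$ to $\sigma_j$ reads the letter $z_j$.

\medskip
\noindent\textbf{Type 2: The filling pattern of a word.}
Let $x=x_1\cdots x_n$, where $n\geq4$ is even, $x_j\in V_1$ for odd $j$, and $x_j\in V_2$ for even $j$. The disc has boundary vertices $b_j$ and interior vertices $c_j,d_j,o$, with indices modulo $n$. Its triangles are
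\[
b_jb_{j+1}c_j,\qquad b_jc_jd_j,\qquad b_jd_jc_{j-1},\qquad d_jc_jd_{j+1},\qquad d_jd_{j+1}o.
\]
The colours of $(b_j,d_j)$ are $(1,2)$ for odd $j$ and $(2,1)$ for even $j$. The vertices $c_j$ and $o$ have colour $3$. Every edge carries a letter.

Each vertex of a filling pattern has a \emph{link relator}, to which we give the colour of the vertex. At an interior vertex it is the word read by a small loop around it. At $b_j$ it is $\lambda_jx_j^{-1}$, where $\lambda_j$ is the five-letter word read by entering the disc across $b_{j-1}b_j$, passing around $b_j$, and leaving across $b_jb_{j+1}$. The naming pattern has no link relators. We record three properties of filling patterns.
\begin{enumerate}[label=(L\arabic*)]
\item Each letter in $Z_{ij}$ occurs exactly once among the link relators of colour $i$.
\item The pattern letters in a link relator, read cyclically, change their type at least four times.
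\item The link relators imply $x=1$.
\end{enumerate}
For (L3), note that $\lambda_1\cdots\lambda_n$ is freely conjugate to the word read by a loop around all interior vertices.

Given a triangle $\VV$ and a pattern, put $E^+_{ij}=E_{ij}*F(Z_{ij})$. Let $V_i^+$ be the quotient of $V_i*F(Z_{ij}\cup Z_{ik})$ by the link relators of colour $i$, where $\{i,j,k\}=\{1,2,3\}$. By (L1) and (L2), we can use each link relator to eliminate a letter of type $\{i,k\}$. Thus
\begin{equation}\label{eq:plus}
V_i^+=V_i*F_i,\quad\text{where $F_i$ is free with a basis containing $Z_{ij}$.}
\end{equation}
The same holds with $j$ and $k$ interchanged. So we obtain a triangle $\VV^+$.

\begin{proposition}\label{prop:fold}
Let $(U,R)$ be a \textup{(}strictly\textup{)} admissible presentation over $\VV$ with group $G$.
\begin{enumerate}
\item For the naming pattern and $w\in X$, the presentation with the additional relator $z_1\cdots z_6w^{-1}$ is \textup{(}strictly\textup{)} admissible over $\VV^+$.
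\item For the filling pattern of a word $x$ that is trivial in $G$, the presentation $(U,R)$ is \textup{(}strictly\textup{)} admissible over $\VV^+$.
\end{enumerate}
\end{proposition}
\begin{proof}
In (1), call $\sigma_0$ and $\sigma_6$ \emph{old}, and put $f_{\sigma_0}=1$ and $f_{\sigma_6}=w$. In (2), place an old triangle $\sigma$ outside each edge $b_jb_{j+1}$, and put $f_\sigma=x_1\cdots x_j\in G$. All other triangles of the pattern are \emph{new}. Let $F$ be free on symbols $f_\sigma$, one for each new triangle, and let $G^+$ be the group of the presentation over $\VV^+$.

Send the letter that crosses from $\sigma$ to $\sigma'$ to $f_\sigma^{-1}f_{\sigma'}$. This respects all relators and defines an isomorphism $G^+\to G*F$. Its inverse sends $f_\sigma$ to the word read by a path to $\sigma$ from the initial old triangle.

The letters in the basis of $F_i$ from~\eqref{eq:plus} form a forest in the dual graph of the pattern, with at most one old triangle in each component. Indeed, each triangle has just one vertex of colour $i$, and in (2) we have removed one letter from the link of each such vertex. Root each component, at its old triangle if it has one. For each non-root $\sigma$, replace $f_\sigma$ by the letter leading to $\sigma$. This change of basis shows that our letters belong to a basis of a free complement of $G$ in $G*F$. Hence $V_i^+$ embeds into $G^+$.

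Attach the pattern to $Y$ by identifying each old triangle $\sigma$ with $f_\sigma\Delta$. In (1), also attach the cell of the new relator. Doing so $G$-equivariantly yields a complex~$Y'$. Every new edge has a new vertex, and a new vertex has at most one old neighbour of each colour in the pattern. So $Y'$ is a coloured complex. Paths in a copy of the pattern can be pushed into $Y$ at linear cost. Thus $Y'$ is quasi-isometric to $Y$ and satisfies a linear isoperimetric inequality.

Now regard $G*F$ as a multiple HNN extension of $G$ over trivial subgroups. Over its Bass--Serre tree, form the tree-like union of the translates of $Y'$ in which $g\sigma$ is identified with $gf_\sigma\Delta$, for all $g\in G^+$ and all new $\sigma$. The group $G^+$ acts freely and transitively on the resulting translates of $\Delta$. The stabilizer of the vertex $V_i$ is generated by $V_i$ and the elements $f_\sigma^{-1}f_{\sigma'}$, where $\sigma$ and $\sigma'$ share a vertex of colour $i$ in the pattern. As links in the pattern are connected, this stabilizer is $V_i^+$. Likewise the edge stabilizers are the $E_{ij}^+$. The union is therefore the complex of the presentation over $\VV^+$, and Lemma~\ref{lem:gluing} completes the proof.
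\end{proof}

\section{The triangle of a program}\label{sec:program}

From now on $E_{12},E_{13},E_{23}$ are copies of the group $E$ from Lemma~\ref{lem:E}, and $K$ is the group from Theorem~\ref{thm:main}. Let $\varphi_e$ denote the partial function computed by the program $e$.

A \emph{request} consists of a pattern and a finite set $\Phi$ of non-trivial elements of the groups $E_{ij}*F(Z_{ij})$. We read $\varphi_e(1),\varphi_e(2),\dots$ as requests and serve them in this order. To serve the $k$-th request, we assign to each letter in $Z_{ij}$ an element $t_n\in E_{ij}$ so that no element of $\Phi$ is killed. The indices $n$ must be distinct, larger than all indices assigned before, and larger than the time needed to compute $\varphi_e(1),\dots,\varphi_e(k)$. We take the first such assignment, which exists by Lemma~\ref{lem:E}.

The elements assigned in naming patterns are called \emph{names}. For a filling pattern we require each $x_j$ to be $1$, an earlier name, or the inverse of one, taken from an edge group of the appropriate vertex. The sequence of requests ends as soon as a value is undefined or not of this form. For every $e$ and $n$, we can determine in finite time whether and where $t_n$ is assigned.

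Let $\mathcal S_i$ be the set of link relators of colour $i$ in all requests of $e$, with the assigned elements substituted. Put
\[
P_i=P_i(e)=(E_{ij}*E_{ik})/\ncl{\mathcal S_i}.
\]
When $e$ and $i$ are fixed we write $P,E,E'$ for $P_i,E_{ij},E_{ik}$. In a group containing $P$, a non-trivial element is \emph{peripheral} if it is conjugate into $E$ or $E'$.

\begin{lemma}\label{lem:P}
The groups $E,E'$ are decidable subgroups of $P$. The group $P$ is tame, and its set of peripheral elements is decidable and closed under taking roots. The algorithms are uniform in $e$.
\end{lemma}
\begin{proof}
Let $T\leq E$ and $T'\leq E'$ be the two copies of $T$. As in~\eqref{eq:plus}, the group $\bar T=(T*T')/\ncl{\mathcal S_i}$ is free, and each of $T,T'$ is generated by part of a computable basis. We have $P=E*_T\bar T*_{T'}E'$, so Lemma~\ref{lem:tame} applies. A root of a peripheral element is conjugate into one of the three factors. A non-trivial element of $\bar T$ is peripheral exactly if it is conjugate in $\bar T$ into $T$ or $T'$. For free factors this condition is decidable and passes to roots.
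\end{proof}

In the next lemma we draw diagrams over the free product $E*E'$ with the syllables at the corners, including the exterior corners. The product of the labels around each vertex is trivial in $E$ or in $E'$.

\begin{lemma}\label{lem:Parea}
An alternating word with $n$ syllables in $E,E'$, $n$ even, that is trivial in $P$ bounds a diagram with at most $n$ cells labelled by $\mathcal S_i$.
\end{lemma}
\begin{proof}
Call a syllable of a cyclic link relator \emph{marked} if it contains a letter of its filling pattern. By (L2), each relator has at least four marked syllables. Any other syllable is a name or its inverse. By (L1), the marked syllables and the names in $E$ are part of a basis of $T$, and similarly in $E'$.

Take a diagram with the fewest cells. If an interior vertex had a marked corner, then it would have two mutually inverse marked corners with trivial product between them. By (L1), their cells would be mirror images and could be cancelled. So all corners at interior vertices are unmarked, and each interior vertex has at least two corners. Give marked corners the angle $0$ and the other corners of cells the angle $\pi$. Then cells have curvature at most $-2\pi$, interior vertices at most $0$, and boundary vertices at most $\pi$. The total curvature is $2\pi$, so there are at most $n/2$ cells.
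\end{proof}

\subsection*{A finitely presented overgroup}
Let $Q$ be the free product of $K$ and all the groups $P_i(e)$. It is tame. We embed it into a finitely presented group $M$, applying Lemma~\ref{lem:higman} only to subgroups that meet the conjugates of $Q$ trivially. The device is Kilian's randomization of a product~\cite{Kilian}.

Let $A$ be the free product of $Q$ and the free group on symbols $\alpha_q$ and $r_{p,q,m}$, where $p,q\in Q$ and $m\in\mathbb Z/6$. Put $\beta_q=\alpha_q^{-1}q$. For each pair $p,q$ define
\[
(\xi_1,\dots,\xi_6)=(\alpha_p,\beta_p,\alpha_q,\beta_q,\beta_{pq}^{-1},\alpha_{pq}^{-1}).
\]
Define elements $y_{p,q,m}$ by the first of the following relations. The second then holds too:
\begin{equation}\label{eq:kilian}
y_{p,q,m}=r_{p,q,m-1}^{-1}\,\xi_m\,r_{p,q,m},\qquad y_{p,q,1}\cdots y_{p,q,6}=1.
\end{equation}
These relations present $A$ on the generators $\alpha,\beta,r,y$, since eliminating the $y$'s leaves the multiplication table of $Q$ for the elements $\alpha_q\beta_q$.

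Let $C_1,C_2,C_3$ be generated by the $\alpha$'s, the $\beta$'s and the $r$'s, respectively. Let $C_4$ be generated by the $y_{p,q,m}$ with $m\in\{1,3,6\}$, and $C_5$ by those with $m\in\{2,4,5\}$. Put
\[
I_1=\{1,3,4\},\quad I_2=\{2,3,5\},\quad I_3=\{4,5\},\qquad W_j=\langle C_k\mid k\in I_j\rangle.
\]
We obtain a basis of a free complement of $Q$ in $A$ by taking the $\alpha$'s and $r$'s, or the $\beta$'s and $r$'s, or the $\alpha$'s together with $r_{p,q,0}$ and any five of the six $y_{p,q,m}$ for each pair $p,q$. Hence each $C_k$ is free on its given generators, the $C_k$ and $W_j$ are decidable, and each $W_j$ lies in a free complement of $Q$. In particular, for each $P=P_i(e)$ there are decompositions with decidable factors
\begin{equation}\label{eq:complement}
A=P*A_j,\qquad W_j\leq A_j\qquad(j=1,2,3).
\end{equation}

Let $N$ be the amalgam of $A$ with five copies $B_1,\dots,B_5$ of $E_0$, where $C_k$ is identified with $T\leq B_k$ by a computable bijection of bases. The finitely generated subgroup $N_j=\langle B_k\mid k\in I_j\rangle$ is the amalgam of $W_j$ with these $B_k$. Reduced words for the same element differ only by elements of the amalgamated subgroups. Therefore
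\begin{equation}\label{eq:Nj}
\parbox{0.85\textwidth}{a reduced word $a_0b_1a_1\cdots b_na_n$ of $N$ lies in $N_j$ if and only if all $a_m$ lie in $W_j$ and all $b_m$ lie in groups $B_k$ with $k\in I_j$.}
\end{equation}
So $N_j$ is decidable and tame. Embed it into a finitely presented tame group $H_j$ by Lemma~\ref{lem:higman}, and let $M$ be the amalgam of $N$ with $H_1,H_2,H_3$ along $N_1,N_2,N_3$.

\begin{lemma}\label{lem:M}
The group $M$ is tame and finitely presented.
\end{lemma}
\begin{proof}
Tameness follows from Lemma~\ref{lem:tame}. The group $N$ is the quotient of $B_1*\dots*B_5$ by the relations~\eqref{eq:kilian}, each of which takes place in one $N_j$. Hence $M$ is obtained from $H_1*H_2*H_3$ by identifying the two copies of each of the finitely generated groups $B_3,B_4,B_5$.
\end{proof}

\subsection*{The vertex groups}
Fix $e$ and $i$. Suppose that $W'$ is an amalgam or HNN extension of a group $W\geq P$ along subgroups without peripheral elements. Then each peripheral element of $W'$ fixes exactly one vertex of the Bass--Serre tree. Consequently, an element of $W$ is peripheral in $W'$ only if it is peripheral in $W$, and the other factors contain no peripheral elements. If the peripheral elements of $W$ are closed under roots and decidable, then so are those of $W'$, in the setting of Lemma~\ref{lem:tame}.

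This applies to $P\leq A$, and by~\eqref{eq:complement} to $A\leq N$. An element of $N_j$ that is elliptic in the splitting of $N$ is conjugate into $W_j$ or some $B_k$, so it is not peripheral. Thus the observation applies to $N\leq M$ as well. Fix $c\in C_1\setminus\{1\}$. We may now construct, uniformly in $e$, a tower of tame groups
\[
M_0=M,\qquad M_{n+1}=\langle M_n,s_n\mid s_n^{-1}v_ns_n=c\rangle,
\]
where $v_n\in M_n$ runs through all non-trivial, non-peripheral elements of the union. Let $V_i=V_i(e)$ be this union. It is tame, and
\begin{equation}\label{eq:classes}
\text{every non-trivial element of $V_i$ is peripheral or conjugate to $c$.}
\end{equation}
The groups $V_i$ and $E_{ij}$ form the \emph{triangle $\VV(e)$ of the program $e$}. It is computable uniformly in $e$, whether or not the computations of $e$ terminate.

\section{Programs with finitely many requests}\label{sec:models}

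We enrich $\VV(e)$ by constants for all its elements and, in each vertex group, by predicates for the decidable subgroups
\[
P,\ A_j,\ A,\ C_k,\ W_j,\ B_k,\ N_j,\ N,\ H_j,\ M_n,\ \langle v_n\rangle,\ \langle c\rangle .
\]
Suppose that the first $k$ requests of $e$ are known. Let $\rho$ be a pattern that is allowed as the next request, or let $\rho=\emptyset$, in which case $\VV^+=\VV$. Add constants for the letters of $\rho$. The theory $\Sigma_k(\rho)$ has the following axioms.
\begin{enumerate}[label=(S\arabic*)]
\item The axioms for a triangle, and all true atomic and negated atomic sentences about elements of $\VV(e)$. The predicates define subgroups, with the inclusions given by the construction, and the two edge groups lie in $P$. The normal form theorems hold for the splittings~\eqref{eq:complement} and for those defining $N$, $M$ and the $M_{n+1}$. Statement~\eqref{eq:Nj} holds. The predicates for $\langle v_n\rangle$ and $\langle c\rangle$ centralize $v_n$ and $c$, respectively.
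\item Every non-trivial element of $E_{ij}*F(Z_{ij})$, read as a term, is non-trivial.
\item The link relators of $\rho$ hold. The conclusion of Lemma~\ref{lem:Parea} holds in each vertex group, with $\mathcal S_i$ replaced by the link relators of colour $i$ of the first $k$ requests and of $\rho$.
\end{enumerate}
Statements about words stand for one axiom for each length. In (S3) only finitely many diagram shapes occur for each length, so these axioms are first-order. The theory is recursively enumerable, uniformly in the data. The axioms (S1) are always true in $\VV(e)$. Lemma~\ref{lem:Parea} and the rule for serving requests give the following.

\begin{lemma}\label{lem:sound}
If $e$ makes exactly $k$ requests, then $\VV(e)$ satisfies $\Sigma_k(\emptyset)$. If $e$ makes exactly $k+1$ requests and the last one is $(\rho,\Phi)$, then $\VV(e)$, with the assigned elements, satisfies the axioms \textup{(S1)} and \textup{(S3)} of $\Sigma_k(\rho)$ and the axioms \textup{(S2)} for the elements of $\Phi$.\qed
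\end{lemma}

\begin{lemma}\label{lem:models}
Suppose that $e$ makes exactly $k$ requests. Then every model of $\Sigma_k(\rho)$ is obtained from $\VV(e)^+$ by three edge enlargements followed by three vertex enlargements.
\end{lemma}
\begin{proof}
Fix $i$, and use bold letters for the sorts and predicates of the model. By (S1) the model contains $\VV(e)$, and by (S2) we have $E^+\leq\mathbf E$ and $E'^+\leq\mathbf E'$. For $P\leq W\leq V_i$, let $W^+$ arise from $W$ by adjoining the letters and link relators of $\rho$ at colour $i$. Then~\eqref{eq:plus} holds for $W$. Put
\[
W^\sharp=\mathbf E*_{E^+}W^+*_{E'^+}\mathbf E'=P^\sharp*_PW.
\]
We must show that the natural map $V_i^\sharp\to\mathbf V_i$ is injective. We prove this for $W^\sharp$ successively for $W=P,A,N,M_0,M_1,\dots$.

Since $e$ makes no further requests, $P^\sharp$ is the quotient of $\mathbf E*\mathbf E'$ by the link relators in (S3). These axioms therefore say that $P^\sharp$ embeds. Its image lies in $\mathbf P$. By (S1), the subgroups $\mathbf P$ and $\mathbf A_j$ generate their free product. So $A^\sharp=P^\sharp*A_j$ embeds, and $A^\sharp\cap\mathbf A_j=A_j$. It follows that
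\begin{equation}\label{eq:transverse}
A^\sharp\cap\mathbf W_j=W_j\quad(1\le j\le 3)\qquad\text{and}\qquad A^\sharp\cap\mathbf C_m=C_m\quad(1\le m\le 5).
\end{equation}

Each later group is an amalgam or HNN extension of its predecessor $W$, and the corresponding groups with $\sharp$ are related in the same way. Suppose that $W^\sharp\cap\mathbf D=D$ for each associated subgroup $D$. Then reduced words remain reduced in the model, and the normal form axioms give the next embedding. For the step from $A$ to $N$ this condition is~\eqref{eq:transverse}. For the step from $N$ to $M$ it follows from~\eqref{eq:Nj} and~\eqref{eq:transverse}.

In the remaining steps $D=\langle v\rangle$, where $v\in W$ is non-trivial and not peripheral. As $\mathbf D$ centralizes $v$, it suffices to show that the centralizer of $v$ in $W^\sharp$ lies in $W$. By~\eqref{eq:plus} there is a retraction $W^+\to W$ that maps $E^+$ onto $E$. So $v$ is not conjugate in $W^+$ into $E^+$, and similarly not into $E'^+$. Hence $v$ fixes only the vertex $W^+$ of the Bass--Serre tree of $W^\sharp$. Its centralizer thus lies in $W^+=W*F_i$, and therefore in $W$.
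\end{proof}

\begin{corollary}\label{cor:provable}
Suppose that $e$ makes exactly $k$ requests and that $(U,R)$ is strictly admissible over $\VV(e)$. Then $\Sigma_k(\emptyset)$ proves a certificate for $(U,R)$. In both cases of Proposition~\ref{prop:fold}, with an allowed pattern $\rho$, the theory $\Sigma_k(\rho)$ proves a certificate for the resulting presentation. The same holds for admissibility.
\end{corollary}
\begin{proof}
Combine Lemma~\ref{lem:models} with Proposition~\ref{prop:fold}, Corollary~\ref{cor:enlarge} and Proposition~\ref{prop:certificate}.
\end{proof}

Applied to an ultrapower, Lemma~\ref{lem:models} also classifies the elements of the group.

\begin{lemma}\label{lem:classify}
Suppose that $e$ makes finitely many requests, and let $(U,R)$ be admissible over $\VV(e)$ with torsion-free group $G$. Then every element of $G$ fixes a vertex of $Y$ or is loxodromic and WPD. In particular, $(U,R)$ is strictly admissible.
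\end{lemma}
\begin{proof}
Let $G^*$ and $Y^*$ be the group and the complex of $(U,R)$ over ${}^*\VV(e)$. By (A2) and \L o\'s's theorem, $G^*$ is the subgroup of ${}^*G$ represented by sequences of bounded length. Lengths in $G^*$ and distances in $Y^*$ are ultralimits of those in $G$ and $Y$. By Lemmas~\ref{lem:sound} and~\ref{lem:models}, there are chains
\[
G=G_0\leq\dots\leq G_6=G^*,\qquad Y=Y_0\subseteq\dots\subseteq Y_6=Y^*,
\]
in which each step is as in Corollary~\ref{cor:enlarge}.

Suppose that infinitely many elements of $G$ move two vertices $y,y'\in Y$ by at most $\varepsilon$. They define $h\in G^*\setminus G$ with the same property, say $h\in G_{j+1}\setminus G_j$. The pieces $Y_j$ and $hY_j$ are separated by a simplex, which is within distance $\varepsilon$ of both $y$ and $y'$. So $d(y,y')\leq2\varepsilon+1$. Hence all loxodromic elements are WPD.

Now let $g\neq1$ be non-loxodromic. By~\eqref{eq:small}, a sequence of conjugates of $g$ defines an element $h\in G^*$ with bounded orbits. Applying Lemma~\ref{lem:gluing}(3) repeatedly, we see that $h$ fixes a vertex of $Y^*$ or is conjugate to an element of $G$ with bounded orbits. By \L o\'s's theorem, $g$ fixes a vertex of $Y$ or has bounded orbits. In the latter case $z=(g^n)_n$ belongs to $G^*$. As $g$ has infinite order, $z\in G_{j+1}\setminus G_j$ for some $j$. Since $z$ commutes with $g$, the element $g$ fixes the distinct vertices $G_j$ and $zG_j$ of the Bass--Serre tree of $G_{j+1}$, and hence an edge. So $g$ fixes a vertex of $Y^*$, and by \L o\'s's theorem a vertex of $Y$.
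\end{proof}

\section{The finitely presented groups}\label{sec:proof}

Let $S\subseteq V_1\sqcup V_2\sqcup V_3$ be the union of finite generating sets of the three copies of $M$. We describe an algorithm with a parameter $e$. It issues requests and maintains a \emph{current presentation} over $\VV(e)$, initially $(\emptyset,\emptyset)$. Below, $k$ is the number of requests issued so far. The algorithm performs tasks of five kinds, one at a time.

\medskip
\noindent\textbf{Task 1: Naming a letter $w\in X$.}
Let $\rho$ be the naming pattern. Search for a proof from $\Sigma_k(\rho)$ of a certificate for the current presentation with the additional relator $z_1\cdots z_6w^{-1}$. Let $\Phi$ be the set of elements whose axioms (S2) are used in the proof. Issue the request $(\rho,\Phi)$. Then simulate $e$ until it makes its $(k+1)$-st request, compute the assigned elements, and add the relator with these elements substituted.

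\medskip
\noindent\textbf{Task 2: Filling a word in names that has been found to be trivial.}
Insert letters $1$ to bring the word into the form required for a filling pattern $\rho$. This is possible since every name lies in $V_1$ or $V_2$. Proceed as in Task~1, without changing the presentation.

\medskip
\noindent\textbf{Task 3: Conjugating a word $g$.}
Search for an extension of the current presentation, a proof from $\Sigma_k(\emptyset)$ of a certificate for it, and a derivation showing that $g$ is conjugate into a vertex group in it. Make this extension the current presentation.

\medskip
\noindent\textbf{Task 4: Treating a non-elementary torsion-free hyperbolic group $H$.}
Proceed as in Task~3, but with derivations showing that $S$ lies in a homomorphic image of $H$.

\medskip
\noindent\textbf{Task 5: Stopping.}
If a non-trivial element of some $V_i$ has been found to be trivial in the current group, stop forever.

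\medskip
Between tasks, the algorithm advances enumerations of the letters, the words and the trivial words of all presentations obtained so far, and of the finite presentations of the groups $H$. The latter can be enumerated because hyperbolicity can be certified together with a hyperbolicity constant~\cite{Pap}, from which one decides whether the group is torsion-free and whether it is elementary. The resulting tasks enter a queue. Thus, if no task stops the algorithm or runs forever, every possible task is eventually performed.

Let $\psi(e,k)$ be the $k$-th request issued with parameter $e$, if there is one. This is a partial computable function. By Kleene's recursion theorem~\cite[Chapter~11]{Rogers}, there is a program $e$ with $\varphi_e=\psi(e,\cdot)$. We fix this $e$. Its requests are exactly those of the algorithm, so the simulations in Tasks~1 and~2 terminate.

\begin{lemma}\label{lem:invariant}
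If no request is issued after the start of some task, then the presentation that is current at the start of that task is strictly admissible over $\VV(e)$.
\end{lemma}
\begin{proof}
For the first task, the hypothesis says that $P_i=E_{ij}*E_{ik}$ for all $i$. Then $\VV(e)$ is obtained by enlargements from the triangle of trivial groups, and Corollary~\ref{cor:enlarge} applies. For a later task, the preceding task has proved a certificate for the current presentation. By the hypothesis and Lemma~\ref{lem:sound}, all axioms used in this proof are true in $\VV(e)$. Apply Proposition~\ref{prop:certificate}(1).
\end{proof}

\begin{proposition}\label{prop:runs}
The algorithm never stops, and it completes every task.
\end{proposition}
\begin{proof}
Suppose that some task stops the algorithm or searches forever. Then no request is issued after its start. By Lemma~\ref{lem:invariant}, the current presentation is strictly admissible. Its group is torsion-free, by (A3) and since the $V_i$ are.

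By (A1), the task is not Task~5. In Tasks~1 and~2 the search succeeds by Corollary~\ref{cor:provable}. Consider Task~3. By Lemma~\ref{lem:classify}, either $g$ is already conjugate into a vertex group, or Lemma~\ref{lem:extend}(1) applies. In both cases there is an admissible extension with torsion-free group that meets the requirement. For Task~4 such an extension is provided by Lemma~\ref{lem:extend}(2). It is strictly admissible by Lemma~\ref{lem:classify}, so $\Sigma_k(\emptyset)$ proves a certificate for it by Corollary~\ref{cor:provable}. Hence these searches succeed too, a contradiction.
\end{proof}

We are now ready to prove the results stated in the introduction.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $G$ be the direct limit of the groups of the successive presentations over $\VV(e)$. If a non-trivial element of some $V_i$ were trivial in $G$, it would be trivial at a finite stage, and the algorithm would eventually stop. So the $V_i$ embed into $G$ by Proposition~\ref{prop:runs}. In particular, $G$ is infinite and contains $K$.

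We show that $G$ is finitely presented. Take the free product of the three copies of $M$. For each pair $i,j$, identify the two copies of the finitely generated subgroup $E_0\leq E_{ij}$. Then impose the naming relators of the elements of $S$, which makes sense since all names lie in these copies of $E_0$. By Lemma~\ref{lem:M}, the resulting group $\Gamma$ is finitely presented. It is generated by names, and there is a natural homomorphism $\Gamma\to G$. This homomorphism is surjective, because Task~1 expresses every generator of $G$ by names. Suppose that a word in names is trivial in $G$. Then Task~2 is performed for it. The link relators of its filling pattern hold in the groups $P_i\leq M$, and all their letters lie in the identified copies of $E_0$. By (L3), the word is trivial in $\Gamma$. Thus $\Gamma\cong G$.

By Task~3, every element of $G$ is conjugate into some $V_i$. Hence $G$ is torsion-free. By~\eqref{eq:classes} and Lemma~\ref{lem:E}, every non-trivial element is conjugate to $a\in E_{ij}$ for one of the three edges, or to $c\in V_i$ for one of the three vertices. This proves (1).

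A non-trivial element of a free group takes a non-trivial value on each copy of $T\leq E_{ij}$ and of $C_1\leq V_i$, since these are free of infinite rank. As $C_1$ contains no peripheral element, the values meet all conjugacy classes. This proves (2). Since $S$ generates $G$, Task~4 gives (3).

Finally, let $L$ be a non-trivial normal subgroup of $G$. If $a$ is taken from an edge group of $V_i$, then $[a,c]$ and $ac$ are non-trivial and not peripheral, by~\eqref{eq:complement} for $j=1$. So both are conjugate to $c$ in $V_i$. It follows that $a\in L$ if and only if $c\in L$. As $L$ contains one of the six representatives above, it contains all of them. Hence $G$ is simple.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:quotient}]
Modify the algorithm as follows. Omit Task~3, let $H$ in Task~4 range over all non-elementary hyperbolic groups, and use the certificates for admissibility. Choose a fixed point $e$ for this algorithm. Lemma~\ref{lem:invariant} holds with ``admissible'' in place of ``strictly admissible''. Proposition~\ref{prop:runs} then follows from (A1), Corollary~\ref{cor:provable} and Lemma~\ref{lem:extend}(2), none of which requires torsion-freeness. The first two paragraphs of the preceding proof show that the limit group is infinite, finitely presented and generated by $S$. By Task~4, it is a quotient of every $H$.
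\end{proof}

\end{document}
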